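\documentclass{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{The Koml\'os--Major--Tusn\'ady Theorem for Rough Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use a dyadic coupling based on empirical measures to prove that a differential equation driven by $n$ steps of a rescaled random walk in $\R^d$ can be kept within $\log n/\sqrt n$ of its diffusion limit, uniformly in time. The steps need only have an exponential moment, and the vector fields need not commute or be elliptic. The rate cannot be improved.

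The same rate is obtained for random walks in free nilpotent groups and for equations driven by Markov chains with an atom. We also find the optimal exponent in Donsker's theorem for the H\"older rough path metrics.
\end{abstract}

\section*{Introduction}

The solution of a differential equation
\begin{equation}
dy_t=V(y_t)\,dx_t  \label{ODE}
\end{equation}
becomes a continuous function of the signal $x$ once $x$ is given together with its iterated integrals, that is, as a path in a free nilpotent group $G^m(\R^d)$ \cite{Ly}. Friz and Victoir \cite{FV} determined which group valued paths are limits of smooth signals, and showed that these limits form a Polish space. They ended by pointing to limit theorems on this space, and to the speed at which approximations of the Brownian rough path solve stochastic differential equations. The two themes meet in the most classical approximation, the random walk. Donsker's theorem does hold in rough path topology \cite{BFH}, and it is natural to ask for its exact speed.

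For the signal alone the answer is known. Koml\'os, Major and Tusn\'ady \cite{KMT} coupled a real random walk having an exponential moment with a Brownian motion, so that after rescaling the two are within $\log n/\sqrt n$. The theorem was extended to $\R^d$ by Einmahl \cite{Ei}, in general with a further logarithm, which Zaitsev \cite{Za} removed. These results say nothing about (\ref{ODE}) when the vector fields do not commute, since uniformly close paths can have very different L\'evy areas.

For the equation, Kifer \cite{Ki} and Friz and Kifer \cite{FK} obtained strong approximations with error $n^{-\delta}$ for some $\delta>0$. They allow much more dependence between the steps than we do. Coutin and Decreusefond \cite{CD} gave rates for smooth functionals of the lifted walk. Davie \cite{Da} and Flint and Lyons \cite{FL} used dyadic couplings for a different purpose: their increments are exactly Brownian, and it is the L\'evy areas that are approximated. To our knowledge, even the exponent $1/2$ was not known for general equations driven by the simple random walk in the plane.

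\bigskip

We show that the equation costs nothing. If $X$ is the Euler scheme, the Wong--Zakai approximation, or any other consistent scheme driven by the walk, and $Y$ is the limiting diffusion, then
\begin{equation*}
\Big\|\max_{k\le n}|X_k-Y_{k/n}|\Big\|_{L^q}\le C\,\frac{\log n}{\sqrt n}\qquad\text{for all }q<\infty ,
\end{equation*}
with one coupling for all equations (Theorem \ref{main}).

The first section contains two preliminary estimates. The second constructs the coupling. We keep the dyadic scheme of \cite{KMT}, but condition on the \emph{empirical measure} of a block instead of its sum. The only normal approximation then needed is for sums of random signs. Exchangeability was used earlier for strong embeddings on the line in \cite{Ch,BG}. Our coupling is local, and its errors are conditionally centred. In the third section these two properties show that each of the $\log n$ dyadic scales contributes about $n^{-1/2}$ to the error in (\ref{ODE}): the area terms form a martingale, and the higher terms are small enough without cancellation. The fourth section deals with Markov chains, and the last with optimality. The theorems of \cite{KMT,Ei,Za} are not used.

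The letters $C$ and $c$ stand for positive constants whose values change freely but never depend on $n$.

\section{Probabilistic Preliminaries}

We refer to \cite{FVb} for rough paths and to \cite{Ku} for stochastic flows. We write $\|\cdot\|_q$ for the $L^q$ norm, and $\br{y}=1+|y|$.

\subsection{Walks and Schemes}

Throughout, $\xi,\xi_1,\xi_2,\dots$ are i.i.d.\ vectors in $\R^d$ with
\begin{equation}
\E\xi=0,\qquad \Cov\,\xi=\Id,\qquad \E e^{\lambda|\xi|}<\infty\ \text{ for some }\lambda>0. \tag{H}
\end{equation}
The vector fields $V_1,\dots,V_d,b$ on $\R^\ell$ are either all smooth and bounded, with bounded derivatives of every order (the \emph{bounded case}), or all linear. We put
\begin{equation*}
V(y)x=\sum_k V_k(y)x^k,\qquad V_{kl}=(DV_l)V_k,\qquad V_0=b-\tfrac12\sum_kV_{kk}.
\end{equation*}
The diffusion driven by a Brownian motion $B$ is the solution of
\begin{equation}
dY=V(Y)\,dB+b(Y)\,dt=V(Y)\circ dB+V_0(Y)\,dt,\qquad Y_0=y_0. \label{SDE}
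\end{equation}
Given $q\ge2$, $h\in(0,1]$ and a random vector $A$, let
\begin{equation*}
[A]_h=h^{-1}|\E A|+h^{-1/2}\|A\|_q .
\end{equation*}

\begin{definition}
Let $n\ge2$ be real. A \emph{scheme with step} $1/n$ is a sequence of jointly measurable random maps $\Psi_k:\R^\ell\to\R^\ell$ such that the pairs $(\xi_k,\Psi_k)$ are independent and, for all $k$ and $y$,
\begin{equation*}
\big[\Psi_k(y)-y-n^{-1/2}V(y)\xi_k-n^{-1}b(y)\big]_{1/n}\le Mn^{-1/2}\br{y}.
\end{equation*}
Its orbit is $X_0=y_0$, $X_k=\Psi_k(X_{k-1})$.
\end{definition}

The Euler scheme has $M=0$. In the bounded case, Taylor's formula shows that the solution of $dy=V(y)dx+V_0(y)dt$ along the rescaled polygonal walk $x$, read at the times $k/n$, is the orbit of a scheme for every $q$. Our constants may depend on $q$, $M$, $y_0$, the time horizon, the law of $\xi$, the dimensions, and bounds for the vector fields.

\begin{lemma}
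\label{compare}
Let $h=1/N$, and let $(\Phi_k,\Phi_k')$, $k\le N$, be independent pairs of random maps. Assume that, for some $\delta\le C$ and all $k,y,y'$,
\begin{gather}
[\Phi_k(y)-y]_h\le C\br y,\qquad [\Phi_k(y')-\Phi_k(y)-(y'-y)]_h\le C|y'-y|, \label{stable}\\
[\Phi'_k(y)-\Phi_k(y)]_h\le\delta\br y. \notag
\end{gather}
Then the two orbits of $y_0$ satisfy $\|\max_k\br{y_k}\|_q\le C$ and $\|\max_k|y_k'-y_k|\|_q\le C\delta$.
\end{lemma}

\begin{proof}
Suppose that an adapted sequence satisfies $[d_k]_h\le u_{k-1}$ conditionally on the past. Split $d_k$ into its conditional mean and a martingale difference. The inequalities of Burkholder and Minkowski give
\begin{equation*}
\Big\|\max_{i\le k}|d_1+\dots+d_i|\Big\|_q^2\le Ch\sum_{i<k}\|u_i\|_q^2 .
\end{equation*}
Apply this to the increments of $y_k$ with $u_k=C\br{y_k}$, and to those of $y_k'-y_k$ with $u_k=C|y_k'-y_k|+\delta\br{y_k}$. Gronwall's lemma concludes in both cases.
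\end{proof}

\subsection{Sums of Random Signs}

The next proof transports mass along the Ornstein--Uhlenbeck flow, as in Otto and Villani \cite{OV} and Bonis \cite{Bo}. Closely related Wasserstein bounds are in \cite{Bo}. We need a single coupling with linear growth in $p$.

\begin{lemma}
\label{signs}
Let $w_1,\dots,w_N\in\R^d$ satisfy $\sum w_i\otimes w_i=\Id$, and let $R=\sum\varepsilon_iw_i$, with independent uniform signs $\varepsilon_i$. There is a coupling of $R$ with a standard Gaussian vector $\gamma$, whose law is a Borel function of $(w_i)$, such that for all $p\ge2$
\begin{equation*}
\|R-\gamma\|_p\le C_d\,p\,\kappa,\qquad \kappa=\Big(\sum|w_i|^6\Big)^{1/4}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $Z$ be an independent standard Gaussian vector, and put $R_\sigma=(R+\sigma Z)/\sqrt{1+\sigma^2}$. The laws of the $R_\sigma$ solve the continuity equation with velocity
\begin{equation*}
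u_\sigma(R_\sigma)=\E[\partial_\sigma R_\sigma\mid R_\sigma]=(1+\sigma^2)^{-3/2}\,\E[Z-\sigma R\mid R_\sigma].
\end{equation*}
As $R$ takes finitely many values, $u_\sigma$ is smooth and globally Lipschitz, locally uniformly in $\sigma>0$. Its flow therefore carries these laws to one another. We shall prove
\begin{equation}
\int_0^\infty\|u_\sigma(R_\sigma)\|_p\,d\sigma\le C_d\,p\,\kappa. \label{speed}
\end{equation}
The flow line through $R_1$ then has limits as $\sigma\to0$ and $\sigma\to\infty$, and they form the required coupling. Its law is Borel in $(w_i)$, being a limit of laws that depend continuously on $(w_i)$.

Put $a_i=w_i\cdot Z/\sigma$ and $\beta_i=|w_i|^2/\sigma^2$. By Bayes' formula, the conditional mean of $\varepsilon_i$ given $R_\sigma$ and the other signs is $\tanh(a_i+\varepsilon_i\beta_i)$. Since $\sum a_iw_i=Z/\sigma$,
\begin{equation*}
\E[R-Z/\sigma\mid R_\sigma]=\E\Big[\sum_i\big(\tanh(a_i+\varepsilon_i\beta_i)-a_i\big)w_i\ \Big|\ R_\sigma\Big].
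\end{equation*}
Write the $i$-th coefficient as $\varepsilon_io_i+m_i$, with $o_i$ and $m_i$ functions of $Z$. Then $|o_i|\le\beta_i$. As a function of $a=a_i$, the term $m_i$ vanishes at $0$ and has derivative $-\frac12(\tanh^2(a+\beta_i)+\tanh^2(a-\beta_i))$. Hence $|m_i|\le|a_i|^3+|a_i|\beta_i^2$. By Cauchy--Schwarz, $\sum|w_i|^4\le\sqrt d\,\kappa^2$. The inequalities of Jensen and Khintchine now give
\begin{align*}
\|u_\sigma(R_\sigma)\|_p&\le C\min(1,\sigma)\Big(\frac{\sqrt p\,\kappa^2}{\sigma^2}+\frac{p^{3/2}\kappa^2}{\sigma^3}+\frac{\sqrt p\,\kappa^4}{\sigma^5}\Big)\\
&\le C\Big(\frac{p^{3/2}\kappa^2}{\sigma^2}+\frac{\sqrt p\,\kappa^4}{\sigma^4}\Big).
\end{align*}
We use this for $\sigma\ge\kappa\sqrt p$, and the trivial bound $C\sqrt p$ for smaller $\sigma$. Integration yields (\ref{speed}).
\end{proof}

\section{A Local Dyadic Coupling}

In this section $n=2^J$, with $J\ge1$. A \emph{block of level} $j\ge0$ is an interval $I=((k-1)2^j,k2^j]$, $k\ge1$. Its length is $L=L_j=2^j$, its left and right halves are $I^-$ and $I^+$, and $i\in I$ refers to its integer points. For a path $f$ on $[0,\infty)$, we write $f_I$ for its increment over $I$, and $\Pi_jf$ for its polygonal interpolation on $2^j\mathbb{N}$. Let $\Lambda(s)=\min(s,1-s)$ on $[0,1]$. Let $\Lambda_I$ be the same tent transported affinely to $I$, and zero elsewhere. Then
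\begin{equation}
\Pi_{j-1}f-\Pi_jf=\sum_{|I|=2^j}(f_{I^-}-f_{I^+})\Lambda_I . \label{haar}
\end{equation}
Let $S$ be the polygonal path with $S(k)=\xi_1+\dots+\xi_k$, and put $H_I=S_{I^-}-S_{I^+}$.

\subsection{The Construction}

Set
\begin{equation*}
x_j=2^j/J,\qquad\theta_j=x_j^{1/8}.
\end{equation*}
At level $j$, a bar denotes the truncation $\bar u=u1_{|u|\le\theta_j}$. Let $\mu_I$ be the empirical measure of $(\xi_i)_{i\in I}$. To each block of level $j\ge1$ we attach an independent source of randomness $U_I$. From $(\mu_{I^-},\mu_{I^+},U_I)$ alone we build the following objects.

\medskip
(a) List the points of $\mu_{I^-}$ and $\mu_{I^+}$, with multiplicity, in independent uniformly random orders $(\eta_k^-)$ and $(\eta_k^+)$, $k\le L/2$. These $L$ vectors are i.i.d.\ with the law of $\xi$.

(b) Draw independent uniform signs $\varepsilon_k$. Let $P_k=(\eta_k^-,\eta_k^+)$ if $\varepsilon_k=1$, and $P_k=(\eta_k^+,\eta_k^-)$ otherwise. By exchangeability, $P=(P_k)$ is independent of $(\varepsilon_k)$. It determines $\mu_I$ and the vectors $v_k=\varepsilon_k(\bar\eta_k^--\bar\eta_k^+)$. Put
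\begin{equation*}
\bar H_I=\sum_k\varepsilon_kv_k,\qquad \Sigma_I=\sum_kv_k\otimes v_k .
\end{equation*}

(c) If $\Sigma_I$ is invertible, apply Lemma \ref{signs} to $w_k=\Sigma_I^{-1/2}v_k$. Draw $\gamma_I$ from the conditional law of $\gamma$ given $R=\Sigma_I^{-1/2}\bar H_I$. If $\Sigma_I$ is not invertible, draw an independent standard Gaussian $\gamma_I$.

\medskip
In both cases $\gamma_I$ is standard Gaussian given $P$, and hence given $\mu_I$. Let $\F_j$ be generated by the $\mu_I$ with $|I|=2^j$ and the $U_I$ with $|I|>2^j$. These $\sigma$-fields decrease with $j$, and the objects of level $j$ are $\F_{j-1}$-measurable. Given $\F_j$, different blocks of level $j$ carry independent objects, and the law of those in $I$ depends only on $\mu_I$. It follows that the $\gamma_I$ are i.i.d., and that those of level at most $j$ are independent of $\F_j$.

Let $B^\circ$ consist of independent Brownian bridges on the unit intervals, independent of all the above. By the L\'evy--Ciesielski construction,
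\begin{equation*}
B=B^\circ+\sum_{|I|\ge2}\sqrt{|I|}\,\gamma_I\Lambda_I
\end{equation*}
is a Brownian motion on $[0,\infty)$. Put
\begin{equation*}
D=S-B,\qquad e_I=H_I-\sqrt{|I|}\,\gamma_I=D_{I^-}-D_{I^+}.
\end{equation*}
We record the two properties on which the third section rests.

\medskip
\emph{Centring.} For $I$ of level $j\ge1$, we have $\E[e_I\mid\F_j]=0$, because $\E[H_I\mid\mu_I]=0$ by symmetry. Moreover $B-\Pi_{j-1}B$ is independent of $\F_{j-1}$.

\emph{Locality.} For $I$ of level $j$, the variables $S_I$, $e_I$ and $(B-\Pi_jB)|_I$ depend only on $(\xi_i)_{i\in I}$, $(U_K)_{K\subset I}$ and $B^\circ|_I$. They are therefore independent from one block of level $j$ to another.

\subsection{The Error in One Block}

We decompose $e_I=e_I^1+e_I^2+e_I^3$, where
\begin{equation*}
e^1_I=H_I-\bar H_I,\qquad e^2_I=\bar H_I-\Sigma_I^{1/2}\gamma_I,\qquad e^3_I=(\Sigma_I^{1/2}-\sqrt L\,\Id)\gamma_I .
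\end{equation*}
Let $Q_I=L^{-1}\sum_{i\in I}|\bar\xi_i|^6$. It has bounded moments of all orders, and $|\Sigma_I|\le CLQ_I^{1/3}$. By Lemma \ref{signs},
\begin{equation}
\E\big[|e_I^2|^p\mid P\big]^{1/p}\le Cp\,(1+Q_I)\quad\text{on }\{\Sigma_I\ge\tfrac L2\Id\},\qquad p\ge2, \label{e2}
\end{equation}
with $C$ independent of $p$. Diagonalising $\Sigma_I$, we also have
\begin{equation}
|e_I^3|\le L^{-1/2}|\Sigma_I-L\,\Id|\,|\gamma_I|. \label{e3}
\end{equation}
Finally, $|\xi-\bar\xi|\le|\xi|^9/x_j$ and $\E\Sigma_I=L\,\Cov\,\bar\xi$. So for $x_j\ge1$,
\begin{equation}
\|\xi-\bar\xi\|_p\le C_p/x_j,\qquad|\E\Sigma_I-L\,\Id|\le CL/x_j . \label{bias}
\end{equation}

\begin{proposition}
\label{node}
Let $\nu_j=1+\min(2^{j/2},J2^{-j/2})$. For $I$ of level $j$ and $p<\infty$, we have $\|e_I\|_p\le C_p\nu_j$. Moreover $\nu_j\le1+\sqrt J$ and $\sum_{j\le J}\nu_j\le CJ$.
\end{proposition}

\begin{proof}
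The claims about $\nu_j$ are clear. For $x_j\le1$ the trivial bound $C_p\sqrt L$ suffices. Otherwise $\nu_j=1+\sqrt L/x_j$. Both $e_I^1$ and $\Sigma_I-\E\Sigma_I$ are sums of $L/2$ independent centred terms. Hence (\ref{bias}) gives
\begin{equation*}
\|e_I^1\|_p\le C_p\nu_j,\qquad \|\Sigma_I-L\,\Id\|_p\le C_p\sqrt L\,\nu_j .
\end{equation*}
With (\ref{e3}) this bounds $e_I^3$. On the event in (\ref{e2}), that estimate bounds $e_I^2$. Off this event $|\Sigma_I-L\,\Id|\ge L/2$, and the conditional $L^p$ norm of $e_I^2$ is at most
\begin{equation*}
C_p|\Sigma_I|^{1/2}\le C_p(1+Q_I)L^{-1/2}|\Sigma_I-L\,\Id|.
\end{equation*}
H\"older's inequality ends the proof.
\end{proof}

\subsection{The Uniform Error}

The following bound is that of \cite{Za}. We need it for our particular coupling.

\begin{proposition}
\label{uniform}
For all $q<\infty$, $\|D(n)\|_q\le C\sqrt J$ and $\|\max_{k\le n}|D(k)|\|_q\le CJ$.
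\end{proposition}

\begin{proof}
By (\ref{haar}) and the law of large numbers, $D(n)=\sum_{j>J}2^{J-j}e_{(0,2^j]}$. So the first bound follows from Proposition \ref{node}.

Fix $K>0$. Call an event \emph{likely} if it fails with probability at most $C_KJe^{-KJ}$. We show that, for large $J$ and each integer $t\in(0,n]$, the inequality $|(D-\Pi_JD)(t)|\le C_KJ$ is likely, with constants independent of $t$. This suffices: take $K$ large, use a union bound, and use the trivial estimate $\|\max_k|D(k)|\|_{2q}\le C\sqrt n$ on the exceptional event. Note that if $\E e^{cA}\le e^{C_KJ}$, then $A\le C_KJ$ is likely, for a larger $C_K$.

Let $I_j$ be the block of level $j$ containing $t$. We use $j$ as the subscript of its objects. Let $j_0$ be the first level with $x_{j_0}\ge x_*$, where $x_*=x_*(K)$ is a large constant. Then
\begin{equation*}
(D-\Pi_JD)(t)=(D-\Pi_{j_0}D)(t)+\sum_{j_0<j\le J}(e_j^1+e_j^2+e_j^3)\Lambda_{I_j}(t).
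\end{equation*}
The first term is at most $\sum_{i\in I_{j_0}}(|\xi_i|+|B(i)-B(i-1)|)$. This sum has at most $2x_*J$ terms, so it is likely to be at most $C_KJ$. From now on $j$ ranges over $(j_0,J]$.

\emph{The large steps.} Here the signs matter. Let $\chi$ be the polygonal path whose $i$-th step is $1$ and whose other steps vanish. The levels with $\theta_j<|\xi_i|$ form an interval $(j_0,j']$. By (\ref{haar}), the coefficient of $\xi_i$ in $\sum_je_j^1\Lambda_{I_j}(t)$ is $(\Pi_{j_0}\chi-\Pi_{j'}\chi)(t)$. It lies in $[-1,1]$, and it vanishes unless $i\in I_{j'}$. Let $j(i)$ be the first level above $j_0$ with $i\in I_{j(i)}$. Then
\begin{equation*}
\Big|\sum_je_j^1\Lambda_{I_j}(t)\Big|\le A:=\sum_{i\in I_J}|\xi_i|1_{|\xi_i|>\theta_{j(i)}} .
\end{equation*}
At most $2^j=Jx_j$ indices have $j(i)=j$. By (H) and independence,
\begin{equation*}
\E e^{\lambda A/2}\le\exp\Big(CJ\sum_jx_je^{-\lambda\theta_j/2}\Big)\le e^{CJ}.
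\end{equation*}

\emph{The normal approximation.} Let
\begin{equation*}
\mathcal E_j=\{\Sigma_j\ge\tfrac12L_j\Id,\ Q_j\le2\E|\xi|^6\},\qquad \mathcal E=\bigcap_j\mathcal E_j .
\end{equation*}
By (\ref{bias}) and Bernstein's inequality,
\begin{equation*}
\Prob(\mathcal E_j^c)\le C\exp(-cL_j/\theta_j^6)=C\exp(-cJx_j^{1/4}).
\end{equation*}
So $\mathcal E$ is likely when $x_*$ is large. The event $\mathcal E_j$ depends only on the pairs $P$ of $I_j$. Hence (\ref{e2}) gives $\E[\exp(c|e_j^2|1_{\mathcal E_j})\mid\F_j]\le2$. Conditioning successively on $\F_{j_0+1},\dots,\F_J$, we get
\begin{equation*}
\E\exp\Big(c\sum_j|e_j^2|1_{\mathcal E_j}\Big)\le2^J .
\end{equation*}
Thus $\sum_j|e_j^2|\le C_KJ$ is likely.

\emph{The covariances.} It is likely that $\sum_j|\gamma_j|^2\le C_KJ$. Also $\sum_j|\E\Sigma_j-L_j\Id|^2/L_j\le CJ$ by (\ref{bias}). By (\ref{e3}) and Cauchy--Schwarz, it remains to show that the vector
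\begin{equation*}
\Theta=\big(L_j^{-1/2}(\Sigma_j-\E\Sigma_j)\big)_j
\end{equation*}
is likely to have Euclidean norm at most $C_K\sqrt J$. It lies in a space of dimension at most $d^2J$, whose unit sphere has a $\frac12$-net of at most $5^{d^2J}$ points. So it is enough to prove, for each $K'$ and each unit vector $a=(a_j)$, that
\begin{equation}
\Prob\big(\mathcal E,\ a\cdot\Theta>C_{K'}\sqrt J\big)\le Ce^{-K'J}. \label{net}
\end{equation}
Let a hat denote truncation at level $j$ followed by centring, and put $f_j(\xi)=\hat\xi\otimes\hat\xi-\Cov\,\bar\xi$. Of the two lists attached to $I_j$, call $\eta^{\rm in}$ the one coming from $I_{j-1}$ and $\eta^{\rm out}$ the other. Then
\begin{equation*}
\Sigma_j-\E\Sigma_j=\sum_{i\in I_j}f_j(\xi_i)-\sum_k\big(\hat\eta_k^{\rm in}\otimes\hat\eta_k^{\rm out}+\hat\eta_k^{\rm out}\otimes\hat\eta_k^{\rm in}\big).
\end{equation*}
The first sums contribute to $a\cdot\Theta$ a sum over $i$ of the independent centred variables $\sum_{j\ge j(i)}L_j^{-1/2}a_j\cdot f_j(\xi_i)$. Each is bounded by $C\sum_j\theta_j^2L_j^{-1/2}\le CJ^{-1/2}$. By Young's convolution inequality, their total variance is at most
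\begin{equation*}
C\sum_l\Big(\sum_{j\ge l}2^{(l-j)/2}|a_j|\Big)^2\le C .
\end{equation*}
For the second sums, take the levels in increasing order. At each level reveal $\eta^{\rm in}$, and then the $\eta^{\rm out}_k$ one at a time. The latter are i.i.d.\ and independent of everything revealed before. The contribution is thus a martingale with increments at most $CJ^{-1/2}$. On $\mathcal E$, its predictable variation is at most $C\sum_j|a_j|^2(1+Q_j)\le C$.

Freedman's inequality \cite{Fr} states that a martingale with increments at most $r$ exceeds $y$, while having predictable variation at most $v$, with probability at most $\exp(-y^2/(2v+2ry))$. Applied to each of the two contributions, it gives (\ref{net}).
\end{proof}

\section{Differential Equations Driven by Random Walks}

We keep the notation of the last section. We pass from the Brownian motion to the walk, one scale at a time, through the paths
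\begin{equation*}
Z^j=B+\Pi_jD=\Pi_jS+(B-\Pi_jB),\qquad0\le j\le J .
\end{equation*}
Thus $Z^j$ follows the walk on scales larger than $2^j$, and is Brownian on smaller scales.

\subsection{Shifted Brownian Flows}

The shifts $\Pi_jD$ are not adapted, but rough path theory gives the equations a meaning. The dyadic polygonal approximations of $B$ converge almost surely in rough path metric, translation by a path of bounded variation is continuous, and so is the solution map \cite{FVb}. Hence, outside one null set, the ordinary differential equations driven by the dyadic approximations of $B+g$ converge, for every starting point and every polygonal $g$ with dyadic nodes. The limit is continuous in the starting point and in the node values of $g$. For deterministic $g$ it is the Stratonovich solution. On any block, the resulting flow is a measurable function of the increments of $B+g$ on that block.

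Let $Y^j$ be the solution on $[0,1]$, in this sense, of the Stratonovich equation (\ref{SDE}) driven by $t\mapsto n^{-1/2}Z^j(nt)$.

Fix a block $I=(t_I,t_I+L]\subset(0,n]$ of level $j$. Put
\begin{equation*}
h=L/n,\qquad\sigma=\sqrt h,\qquad\beta_s=L^{-1/2}\big(B(t_I+Ls)-B(t_I)\big).
\end{equation*}
For $a,u\in\R^d$ let $z_s=\beta_s+sa+\Lambda(s)u$. Let $\phi_s(y,\sigma,a,u)$, $s\in[0,1]$, solve
\begin{equation*}
d\phi=\sigma V(\phi)\circ dz+\sigma^2V_0(\phi)\,ds,\qquad\phi_0=y .
\end{equation*}
It is almost surely smooth in $(y,\sigma,a,u)$ \cite{Ku}. Let $a_I=D_I/\sqrt L$ and $u_I=e_I/\sqrt L$, with $u_I=0$ if $j=0$. On the time interval $I/n$, the path $Y^j$ moves by $\phi(\cdot,\sigma,a_I,0)$, and $Y^{j-1}$ moves by $\phi(\cdot,\sigma,a_I,u_I)$.

\begin{lemma}
\label{flow}
Let $p<\infty$, and let $\partial$ be a partial derivative of any order in $(\sigma,a,u)$. For large $n$, at the point $(y,\sigma',\lambda_1a_I,\lambda_2u_I)$,
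\begin{equation*}
\big\|\sup_s|\partial\phi_s|\big\|_p\le C\br y,\qquad\big\|\sup_s|\partial\,\partial_y\phi_s|\big\|_p\le C,
\end{equation*}
uniformly in $I$, $y$, $\sigma'\in[0,\sigma]$ and $\lambda_1,\lambda_2\in[0,1]$.
\end{lemma}

\begin{proof}
First let $(a,u)$ be deterministic, and put $r=|a|+|u|$. The derivatives solve a triangular system of linear It\^o equations. The homogeneous parts have bounded diffusion coefficients, and drift coefficients bounded by $C(1+\sigma r)$. The source terms are polynomials in the lower derivatives, with coefficients bounded by $C(1+r)$. In the linear case all these equations are linear in $y$.

It\^o's formula for even powers, Gronwall's lemma and Burkholder's inequality give, by induction on the order, the two estimates with an extra factor
\begin{equation*}
F(r)=(1+r)^Ce^{C\sigma r}.
\end{equation*}
By Sobolev's embedding, the same holds with a supremum over any unit cube in $(a,u)$ inside the norm.

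Now decompose the expectation according to the cube that contains $(\lambda_1a_I,\lambda_2u_I)$, and use Cauchy--Schwarz. It only remains to bound the moments of $F(|a_I|+|u_I|)$. The variables $a_I$ and $u_I$ have bounded moments of all orders. Moreover
\begin{equation*}
\sigma(|a_I|+|u_I|)\le n^{-1/2}\big(|S_I|+|H_I|+|B_I|+\sqrt L|\gamma_I|\big).
\end{equation*}
By (H), the right side has bounded exponential moments of any fixed order once $n$ is large.
\end{proof}

Taylor's formula in $\sigma$ gives
\begin{equation}
\phi_s=y+\sigma V(y)z_s+\sigma^2\Big(\sum_{k,l}V_{kl}(y)\int_0^sz^k\circ dz^l+V_0(y)s\Big)+\sigma^3R_s . \label{taylor}
\end{equation}
By the lemma, at the points considered there, $R$ and $\partial_uR$ are bounded by $C\br y$ in every $L^p$, uniformly in $s$. Similarly $\partial_y\phi_s=\Id+\sigma DV(y)z_s+O(\sigma^2)$ in every $L^p$.

When $(a,u)=(a_I,0)$, we have $z_1=S_I/\sqrt L$, which is centred. Therefore the maps
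\begin{equation*}
\Phi_I=\phi_1(\cdot,\sigma,a_I,0)
\end{equation*}
satisfy (\ref{stable}), for every $q$.

\subsection{A Koml\'os/Major/Tusn\'ady Type Result}

\begin{theorem}
\label{main}
Assume (H), and let $n\ge2$ and $T>0$. After adjoining independent random variables to the probability space, there is a Brownian motion, which is a function of these and of $(\xi_k)$, with the following property. For all $V$, $b$, $y_0$, $q$ and every scheme with step $1/n$, the diffusion (\ref{SDE}) driven by this Brownian motion satisfies
\begin{equation*}
\Big\|\max_{k\le Tn}|X_k-Y_{k/n}|\Big\|_q\le C\,\frac{\log n}{\sqrt n}.
\end{equation*}
\end{theorem}

\begin{proof}
Multiplying $V$ by $\sqrt\rho$ and $b$ by $\rho$, for a suitable bounded $\rho$, reduces the statement to $T=1$ and $n=2^J$. We may assume $n$ large, since $X$ and $Y$ have bounded $q$-th moments when $n$ is bounded. The Brownian motion is $n^{-1/2}B(nt)$.

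\emph{Consecutive levels, at the grid points.} Fix $1\le j\le J$, and let $\Phi_I'=\phi_1(\cdot,\sigma,a_I,u_I)$. By locality, the pairs $(\Phi_I,\Phi_I')$ of level $j$ are independent. By Proposition \ref{node},
\begin{equation*}
\|\sigma u_I\|_p\le C_p\delta_j,\qquad\text{where }\delta_j=n^{-1/2}\nu_j .
\end{equation*}
Let $z$ be the driver with parameters $(a_I,0)$, and put $m=\int_0^1\Lambda\,dz$. Adding $\Lambda u_I$ to $z$ does not change $z_1$. By integration by parts, it changes $\int_0^1z^k\circ dz^l$ by $u_I^km^l-u_I^lm^k$. So (\ref{taylor}) gives, in every $L^p$,
\begin{equation}
\Phi_I'(y)-\Phi_I(y)=\sigma^2\sum_{k,l}V_{kl}(y)\big(u_I^km^l-u_I^lm^k\big)+O(h\delta_j\br y). \label{area}
\end{equation}
The sum is centred. Indeed, $z_s=sS_I/\sqrt L+\Lambda(s)\gamma_I+z'_s$, where $z'$ is a rescaled piece of $B-\Pi_{j-1}B$. As $\int\Lambda\,d\Lambda=0$,
\begin{equation*}
m=\frac{S_I}{4\sqrt L}+\int_0^1\Lambda\,dz' .
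\end{equation*}
The first term is $\F_j$-measurable, and $\E[u_I\mid\F_j]=0$. The second is centred and independent of $\F_{j-1}$, while $u_I$ is $\F_{j-1}$-measurable. Hence $\E[u_I\otimes m]=0$.

The main term of (\ref{area}) is $O(\sqrt h\,\delta_j\br y)$ in $L^q$. We conclude that $[\Phi_I'(y)-\Phi_I(y)]_h\le C\delta_j\br y$. Lemma \ref{compare} gives
\begin{equation}
\Big\|\max_{k\le1/h}|Y^{j-1}_{kh}-Y^j_{kh}|\Big\|_q\le C\delta_j\qquad\text{for every }q. \label{grid}
\end{equation}

\emph{Consecutive levels, at all times.} Let $y$ and $y'$ be the values of $Y^j$ and $Y^{j-1}$ at time $t_I/n$. By locality, they are independent of the increments of $Z^j$ and $Z^{j-1}$ on $I$. Put $t=(t_I+Ls)/n$. By (\ref{taylor}) and (\ref{grid}), uniformly in $s$ and in every $L^p$,
\begin{align*}
\phi_s(y',\sigma,a_I,u_I)-\phi_s(y',\sigma,a_I,0)&=\sigma V(y')u_I\Lambda(s)+O(\sqrt h\,\delta_j),\\
\phi_s(y',\sigma,a_I,0)-\phi_s(y,\sigma,a_I,0)&=y'-y+O(\sqrt h\,\delta_j),\\
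V(y')&=V(Y_t^{j-1})+O(\sqrt h).
\end{align*}
Taking the maximum of the $O$-terms over the $1/h$ blocks costs a factor $h^{-1/q}\le h^{-1/2}$. With $\Delta_j=\Pi_{j-1}D-\Pi_jD=\sum_{|I|=2^j}e_I\Lambda_I$, we obtain
\begin{equation}
\Big\|\sup_{t\le1}\big|Y_t^{j-1}-Y_t^j-n^{-1/2}V(Y_t^{j-1})\Delta_j(nt)\big|\Big\|_q\le C\delta_j . \label{level}
\end{equation}
The same argument bounds $\sup_t|Y_t^j|$ in every $L^p$, for $0\le j\le J$.

\emph{Summation.} At the top level $I=(0,n]$, we have $Y=\phi(y_0,1,0,0)$ and $Y^J=\phi(y_0,1,D(n)/\sqrt n,0)$. Lemma \ref{flow} and Proposition \ref{uniform} give
\begin{equation*}
\big\|\sup_t|Y^J_t-Y_t|\big\|_q\le C\sqrt{J/n}.
\end{equation*}
Proposition \ref{node}, with a large exponent, gives $\|\sup_{[0,n]}|\Delta_j|\|_q\le Cn^{1/8}$. So (\ref{level}) first yields the crude bound $\|\sup_t|Y_t^j-Y_t|\|_q\le CJn^{-3/8}$, for all $j$ and $q$.

We may therefore replace $V(Y_t^{j-1})$ by $V(Y_t)$ in (\ref{level}), at a cost $CJn^{-3/4}$ for each $j$. The main terms now telescope. Since $\sum_j\delta_j\le CJ/\sqrt n$,
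\begin{equation*}
\Big\|\sup_{t\le1}\big|Y_t^0-Y_t-n^{-1/2}V(Y_t)(\Pi_0D-\Pi_JD)(nt)\big|\Big\|_q\le CJ/\sqrt n .
\end{equation*}
By Proposition \ref{uniform}, $\|\sup_t|Y_t^0-Y_t|\|_q\le CJ/\sqrt n$.

\emph{The last level.} On the block $I=(i-1,i]$, the driver $z$ is $s\xi_i$ plus an independent Brownian bridge. The expectation of $\int_0^1z^k\circ dz^l$ depends only on the mean and covariance of $\xi_i$. It therefore has its Brownian value, which is $\frac12$ if $k=l$ and $0$ otherwise. So the coefficient of $\sigma^2=1/n$ in (\ref{taylor}), at $s=1$, has mean $b(y)$. By the definition of a scheme,
\begin{equation*}
[\Psi_i(y)-\Phi_I(y)]_{1/n}\le Cn^{-1/2}\br y .
\end{equation*}
The pairs $(\Phi_I,\Psi_i)$ are independent. Lemma \ref{compare} gives $\|\max_i|X_i-Y^0_{i/n}|\|_q\le Cn^{-1/2}$, which completes the proof.
\end{proof}

\subsection{Walks in Free Nilpotent Groups}

Let $m\ge2$. We view $G^m(\R^d)$ inside the truncated tensor algebra, with dilations $\delta_r$ and Carnot--Carath\'eodory norm $\|\cdot\|_{CC}$, as in \cite{FV}. Superscripts denote tensor levels. The inhomogeneous H\"older metric, for which the It\^o map is locally Lipschitz, is
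\begin{equation*}
\rho_\alpha(\mathbf x,\mathbf y)=\max_{1\le k\le m}\ \sup_{0\le s<t\le1}\frac{|\mathbf x_{s,t}^k-\mathbf y_{s,t}^k|}{(t-s)^{k\alpha}} .
\end{equation*}
Let $g,g_1,g_2,\dots$ be i.i.d.\ in $G^m(\R^d)$. For an integer $n\ge2$, put $\mathbf W_{k/n}=\delta_{1/\sqrt n}(g_1\otimes\dots\otimes g_k)$. Interpolate by measurably chosen geodesics of constant speed. If $g=\exp\xi$, then $\mathbf W$ is the signature of the rescaled polygonal walk.

Let $A$ be the antisymmetric part of $\E g^2$. The Brownian rough path with area drift $A$ solves $d\mathbf B=\mathbf B\otimes(\circ\,dB+A\,dt)$, $\mathbf B_0=1$.

\begin{corollary}
\label{nilpotent}
Assume that $g^1$ satisfies (H), and that $\|g\|_{CC}$ has moments of all orders. There is a coupling such that, for all $q<\infty$ and $0<\alpha<\beta<1/2$,
\begin{equation*}
\Big\|\max_{k\le n}|\mathbf W_{k/n}-\mathbf B_{k/n}|\Big\|_q\le C\,\frac{\log n}{\sqrt n},\qquad\|\rho_\alpha(\mathbf W,\mathbf B)\|_q\le Cn^{\alpha-\beta}.
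\end{equation*}
\end{corollary}

\begin{proof}
The maps $y\mapsto y\otimes\delta_{1/\sqrt n}g_k$ form a scheme for the linear fields $V(y)x=y\otimes x$ and $b(y)=y\otimes\E g^2$. Here $V_0(y)=y\otimes A$. So the first estimate is Theorem \ref{main}.

Used with $n=k$, that estimate shows that $k^{-1/2}\|g_1\otimes\dots\otimes g_k\|_{CC}$ has bounded moments. Hence so has $(t-s)^{-1/2}\|\mathbf W_{s,t}\|_{CC}$, uniformly in $n$, $s$ and $t$. The same is true of $\mathbf B$. By Kolmogorov's criterion, the $\beta$-H\"older norms of both paths have bounded moments.

Increments are polynomial functions of the endpoints. Combining these facts, we get
\begin{equation*}
|\mathbf W^k_{s,t}-\mathbf B^k_{s,t}|\le\Xi\min\big(n^{-\beta},(t-s)^{k\beta}\big)\le\Xi\,n^{\alpha-\beta}(t-s)^{k\alpha}
\end{equation*}
for all $s<t$, where $\Xi$ has bounded moments of all orders.
\end{proof}

\section{Equations Driven by Markov Chains}

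In this section we are in the bounded case. We use the standard bound
\begin{equation}
\Big\|\sup_{|t-s|\le\delta}|Y_t-Y_s|\Big\|_q\le C\sqrt{\delta\log(1/\delta)},\qquad\delta\le\tfrac12, \label{modulus}
\end{equation}
on bounded time intervals. It follows from the Brownian case by a time change.

\subsection{Random Clocks}

We now let the $k$-th step last a random time $\tau_k/n$. Simply changing time in Theorem \ref{main} would give an error of order $n^{-1/4}$. To avoid this, we pass through a model whose clock has no memory. The idea goes back to Cs\"org\H o, Horv\'ath and Steinebach \cite{CHS}, and was used for real additive functionals by Merlev\`ede and Rio \cite{MR}.

\begin{theorem}
\label{clock}
Let $(\xi_k,\tau_k)$ be i.i.d. Assume that $\xi$ satisfies (H), and that $\tau>0$ has mean $1$ and an exponential moment. Let $(\Psi_k)$ be a scheme with step $1/n$ such that the triples $(\xi_k,\tau_k,\Psi_k)$ are independent. Put $t_k=\tau_1+\dots+\tau_k$. On an extension of the probability space there is a Brownian motion for which the diffusion (\ref{SDE}) satisfies
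\begin{equation*}
\Big\|\max_{k\le Tn}|X_k-Y_{t_k/n}|\Big\|_q\le C\,\frac{\log n}{\sqrt n}.
\end{equation*}
\end{theorem}

\begin{proof}
We may assume that $n$ is large and that $v=\mathrm{Var}\,\tau>0$. We write $\approx$ when the maximum of the difference, over the stated range, has $L^q$ norm at most $C\log n/\sqrt n$.

Write $(\xi,\tau-1)=(A_1\tilde\xi,A_2\tilde\xi)$, where $(A_1,A_2)$ is an injective linear map and $\tilde\xi$ satisfies (H) in dimension $d$ or $d+1$. Apply Theorem \ref{main} to $\tilde\xi$, once with the coefficients $(VA_1,b)$ and once with constant vector fields. We get a Brownian motion $\tilde B$ and a diffusion $\tilde Y$ such that
\begin{equation}
X_k\approx\tilde Y_{k/n},\qquad n^{-1/2}(t_k-k)\approx A_2\tilde B_{k/n}\qquad(k\le Tn). \label{first}
\end{equation}

Put $r=1+v$ and $a=\Cov(\xi,\tau)/v$. Let $\chi_i$ be Bernoulli variables of mean $1/r$. Let $g_i$ be centred Gaussian vectors with covariance $r(\Id-v\,a\otimes a)$, which is nonnegative. All these are independent. The vectors
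\begin{equation*}
\zeta_i=(1-r\chi_i)a+\chi_ig_i
\end{equation*}
satisfy (H). Let $(E_i)$ be the Euler scheme with step $1/n$ driven by them.

Cut the sequence at the successive indices $t_1'<t_2'<\cdots$ where $\chi_i=1$. The pieces are i.i.d. The length $\tau'$ of the first is geometric, with mean $r$ and variance $rv$. The sum of its $\zeta_i$ is $\xi'=(\tau'-r)a+g_{\tau'}$. Thus $(\xi',\tau'-r)$ is centred, has an exponential moment, and has $r$ times the covariance of $(\xi,\tau-1)$. It can therefore be written $\sqrt r\,(A_1\tilde\xi',A_2\tilde\xi')$, with $\tilde\xi'$ satisfying (H).

If $E_0=y$, then $E_{\tau'}-y-n^{-1/2}V(y)\xi'-rn^{-1}b(y)$ equals
\begin{equation*}
\frac1{\sqrt n}\sum_{i\le\tau'}\big(V(E_{i-1})-V(y)\big)\zeta_i+\frac{\tau'-r}{n}\,b(y)+\frac1n\sum_{i\le\tau'}\big(b(E_{i-1})-b(y)\big).
\end{equation*}
The first two terms are centred, the first by optional stopping, and they are $O(n^{-1})$ in every $L^p$. The third is $O(n^{-3/2})$. So $(E_{t_k'})$ is the orbit of a scheme with step $r/n$, driven by $\tilde\xi'$, for the coefficients $(VA_1,b)$.

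Theorem \ref{main} provides a joint law for $(\chi_i,g_i)_i$ and a Brownian motion. We realise it with that Brownian motion equal to $\tilde B$, by drawing the sequence from its conditional law given $\tilde B$. Then
\begin{equation}
E_{t_k'}\approx\tilde Y_{rk/n},\qquad n^{-1/2}(t_k'-rk)\approx A_2\tilde B_{rk/n}\qquad(k\le Tn/r). \label{second}
\end{equation}
A third use of Theorem \ref{main}, now for $(\zeta_i)$, gives a Brownian motion whose diffusion satisfies $E_i\approx Y_{i/n}$ for $i\le2Tn$.

Put $k'=\lfloor k/r\rfloor$. By (\ref{modulus}), (\ref{first}) and (\ref{second}), the variable $\Delta=\max_{k\le Tn}|t_k-t'_{k'}|$ is $O(\log n)$ in every $L^p$. Consider the event that all these times are at most $2Tn$. On it,
\begin{equation*}
X_k\approx\tilde Y_{k/n}\approx\tilde Y_{rk'/n}\approx E_{t'_{k'}}\approx Y_{t'_{k'}/n}\approx Y_{t_k/n}.
\end{equation*}
In the last step we bound the oscillation of $Y$ over time $\Delta/n$ by $1+\Delta/\log n$ times its largest oscillation over time $\log n/n$, and use (\ref{modulus}). The complementary event has probability at most $Ce^{-cn}$. Its contribution is negligible, because $\max_k|\tilde Y_{k/n}-Y_{t_k/n}|$ has bounded moments.
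\end{proof}

\subsection{An Averaging Result}

Let $(\omega_i)_{i\ge0}$ be a Markov chain started at a state whose return time $\tau$ has an exponential moment. Every irreducible finite chain is an example. Let $f$ be a bounded measurable $\R^d$-valued function, and assume that $\xi=\sum_{i<\tau}f(\omega_i)$ is centred. Put
\begin{equation*}
\Sigma=\frac{\E[\xi\otimes\xi]}{\E\tau},\qquad\Gamma=\frac1{\E\tau}\,\E\sum_{i<j<\tau}f(\omega_i)\otimes f(\omega_j),
\end{equation*}
and assume that $\Sigma$ is invertible.

\begin{corollary}
Let $x_0=y_0$ and $x_{i+1}=x_i+n^{-1/2}V(x_i)f(\omega_i)+n^{-1}b(x_i)$. The chain can be coupled with the solution of
\begin{equation*}
dY=V(Y)\Sigma^{1/2}dB+\Big(b+\sum_{k,l}\Gamma^{kl}V_{kl}\Big)(Y)\,dt,\qquad Y_0=y_0,
\end{equation*}
so that $\|\max_{i\le n}|x_i-Y_{i/n}|\|_q\le C\log n/\sqrt n$ for all $q<\infty$.
\end{corollary}

\begin{proof}
The excursions from the initial state are i.i.d. The first one maps $y$ to
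\begin{equation*}
y+\frac{V(y)\xi}{\sqrt n}+\frac1n\Big(\tau b(y)+\sum_{k,l}V_{kl}(y)\sum_{i<j<\tau}f^k(\omega_i)f^l(\omega_j)\Big)+O(\tau^3n^{-3/2}).
\end{equation*}
These maps form a scheme with step $\E\tau/n$ for the stated equation, driven by $(\Sigma\,\E\tau)^{-1/2}\xi$. Theorem \ref{clock}, with the durations $\tau_k/\E\tau$ and $T=\E\tau$, gives the bound at the first $n$ return times.

The longest of the first $n$ excursions has length $O(\log n)$ in every $L^p$. During an excursion, $x$ moves by at most $C/\sqrt n$ times its length, and the motion of $Y$ is controlled by (\ref{modulus}).
\end{proof}

\section{Conclusion}

The rate in Theorem \ref{main} is optimal for every non-Gaussian $\xi$, already when $V=\Id$ and $b=0$. This is B\'artfai's observation \cite{Ba}, which we recall. Choose a unit vector $u$ such that $u\cdot\xi$ is not Gaussian. After replacing $u$ by $-u$ if necessary, the Cram\'er function $\mathcal I$ of $u\cdot\xi$ satisfies $\mathcal I(x)\ne x^2/2$ for some small $x>0$. Let $l=\lfloor\log n/\mathcal I(x)\rfloor$. By the Erd\H os--R\'enyi law \cite{ER}, the largest average of $l$ consecutive steps among the first $n$ tends to $x$. For Gaussian steps it tends to $\sqrt{2\mathcal I(x)}\ne x$. Hence, under any coupling, $\max_{k\le n}|S(k)-B(k)|\ge c\log n$ with probability tending to $1$.

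The exponent $1/2-\alpha$ approached in Corollary \ref{nilpotent} is optimal as well. After rescaling, the first level of $\mathbf W$ on $[0,1/n]$ has a fixed law, which is carried by Lipschitz paths. This law is at a positive Wasserstein distance from Wiener measure. So $\E\rho_\alpha(\mathbf W,\mathbf B)\ge cn^{\alpha-1/2}$ under any coupling.

Theorem \ref{main} also has a consequence that does not mention couplings. For every functional that is $1$-Lipschitz in the uniform norm, its expectations along $(X_k)_{k\le n}$ and along $(Y_{k/n})_{k\le n}$ differ by at most $C\log n/\sqrt n$.

Our construction relies on exchangeability, either of steps or of excursions. We do not know whether the same rate holds for the general mixing sequences of \cite{FK}.

\end{document}
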